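\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\def\pa{\partial}
\def\uv{\underline v}
\def\RR{\mathcal R}

\begin{document}

\title{Sharp Range and Uniqueness of the Larson-Penston Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Larson-Penston self-similar collapse of a gas with pressure $p=k\varrho^\gamma$ was constructed by Guo, Had\v zi\'c and Jang for $\gamma=1$, and by the same authors with Schrecker for $1<\gamma<\frac43$. We settle its existence and uniqueness for every $\gamma>0$: a smooth self-similar collapse whose infall rate $-u/r$ decreases outwards exists if and only if $\frac56<\gamma<\frac43$, and it is then unique. The monotonicity cannot be dropped, since we also construct infinitely many other branches of analytic infalling solutions.
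\end{abstract}

\section{Polytropic Euler-Poisson system}

We study a radially symmetric gas in $\mathbb R^3$ which moves under its own pressure and gravity. Its density $\varrho(t,r)$ and radial velocity $u(t,r)$ obey
\begin{align}
\pa_t\varrho+r^{-2}\pa_r(r^2\varrho u)&=0,\label{E:EP1}\\
\pa_tu+u\pa_ru+\frac{\pa_rp}{\varrho}+\frac{4\pi}{r^2}\int_0^rs^2\varrho(t,s)\,ds&=0,\label{E:EP2}
\end{align}
where $p=k\varrho^\gamma$ with $k,\gamma>0$. The gas is isothermal when $\gamma=1$. Exponents $\gamma<1$ are used in models of molecular clouds, see~\cite{McPu}. Solutions which are invariant under the scaling of~\eqref{E:EP1}--\eqref{E:EP2} and collapse at $t=0$ have the form
\[
\varrho=\frac{\rho(y)}{4\pi t^2},\qquad u=\sqrt{k_0}\,(-t)^{1-\gamma}\tilde u(y),\qquad y=\frac{r}{\sqrt{k_0}\,(-t)^{2-\gamma}},\qquad k_0:=k\gamma(4\pi)^{1-\gamma}.
\]
We set
\[
\omega:=\frac{\tilde u}{y}+2-\gamma,\qquad \mu:=4-3\gamma .
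\]
With $'=\pa_y$, the equations reduce to
\begin{align}
(y^3\rho\omega)'&=\mu y^2\rho,\label{E:MASS}\\
(\gamma-1)\tilde u+y\omega\tilde u'+\rho^{\gamma-2}\rho'+\frac1{y^2}\int_0^ys^2\rho(s)\,ds&=0.\label{E:MOM}
\end{align}

\begin{definition}[Profiles and sonic points]\label{D:PROFILE}
A {\em collapse profile} is a solution $(\rho,\omega)\in C^0([0,\infty))\cap C^\infty((0,\infty))$ of~\eqref{E:MASS}--\eqref{E:MOM} such that
\[
\rho>0\ \text{ on }[0,\infty),\qquad \lim_{y\to\infty}\rho(y)=0,\qquad \lim_{y\to\infty}\omega(y)=2-\gamma .
\]
A point where $y^2\omega^2=\rho^{\gamma-1}$ is {\em sonic}. A {\em Larson-Penston (LP) profile} is a collapse profile with $\omega'\ge0$. Equivalently, its infall rate $-u/r$ is nonincreasing in $r$.
\end{definition}

The isothermal profile was found numerically by Larson~\cite{Larson} and Penston~\cite{Penston}. Polytropic versions were computed by Yahil~\cite{Yahil}, see also~\cite{SuSi}. The first existence proof is due to Guo, Had\v zi\'c and Jang~\cite{GHJ}. For $\gamma=1$ they obtained a real-analytic collapse profile with one sonic point and with
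\begin{equation}\label{E:INFALL}
-\frac23y\le\tilde u(y)<0,\qquad y>0.
\end{equation}
Together with Schrecker~\cite{GHJS} they extended this to $1<\gamma<\frac43$, using interval arithmetic, and showed that their profiles satisfy $\omega'>0$. The monotonicity of the isothermal profile is a basic ingredient in the proof of its radial stability~\cite{GHJS2}. Profiles with oscillating velocity were found numerically by Hunter~\cite{Hunter}, and Sandine~\cite{Sandine1,Sandine2} constructed infinitely many profiles of Hunter's type for $1\le\gamma<\frac65$. If smoothness at the sonic point is given up, numerics produce whole continua of solutions~\cite{WhSu}.

These rigorous results leave open the range $\gamma<1$ and the question of uniqueness. Our main theorem answers both.

\begin{theorem}[Sharp range and uniqueness]\label{T:MAIN}
Let $\gamma>0$. An LP profile exists if and only if
\[
\frac56<\gamma<\frac43 .
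\]
For each such $\gamma$ there is exactly one. It is real-analytic on $[0,\infty)$, even at $y=0$, has a single sonic point, and satisfies
\begin{equation}\label{E:PROPS}
\rho'<0,\qquad\omega'>0,\qquad-\frac23y<\tilde u<0\qquad\text{for }y>0.
\end{equation}
The functions $y^{\frac2{2-\gamma}}\rho$ and $y^{\frac{\gamma-1}{2-\gamma}}\tilde u$ have finite nonzero limits as $y\to\infty$.
\end{theorem}

It is natural to ask whether the bounds~\eqref{E:INFALL} already single out this solution. They do for $\frac56<\gamma\le1$, but not in general.

\begin{theorem}[The role of monotonicity]\label{T:SECOND}
\begin{enumerate}
\item[(a)] If $\frac35\le\gamma\le1$, every collapse profile satisfying~\eqref{E:INFALL} is an LP profile.
\item[(b)] For every integer $j\ge2$ there are $\varepsilon_j>0$ and a smooth function $\gamma_j:[0,\varepsilon_j)\to(1,\frac43)$ with
\[
\gamma_j(0)=\frac43-\frac1{2j}
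\]
and the following property. For $0<\varepsilon<\varepsilon_j$ and $\gamma=\gamma_j(\varepsilon)$ there is a real-analytic collapse profile which has a single sonic point and $\tilde u<0$ on $(0,\infty)$, but is not an LP profile. When $j=3$ it satisfies~\eqref{E:INFALL}.
\end{enumerate}
\end{theorem}

In particular, the solution of~\cite{GHJ} is the case $\gamma=1$ of Theorem~\ref{T:MAIN}. Part (b) shows that solutions of Yahil type in the sense of~\cite{GHJS} (one sonic point, $\rho>0$, $\tilde u<0$) need not be unique.

\begin{remark}
The exponent $\frac56$ has a simple interpretation. Penston's pressureless collapse~\cite{Penston,LBL} produces the density $r^{-12/7}$, and $\frac2{2-\gamma}=\frac{12}7$ precisely when $\gamma=\frac56$. For smaller $\gamma$ the pressure is formally negligible on that solution. This scaling argument concerns only flows close to the pressureless one, and we do not use it.
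\end{remark}

\subsection{Methodology}

We rewrite the problem as an autonomous system for three unknowns $(x,v,\xi)$. Here $x$ is an affine function of $\omega$, $v$ is a normalised slope of $x$, and $\xi$ is the squared relative Mach number. Sonic points lie over a curve $\{\delta(x,v)=0\}$, where $\delta$ is concave in $x$ and convex in $v$. Because of this structure, all signs can be checked by hand.

\begin{itemize}
\item {\em Existence.} As in~\cite{GHJ,GHJS}, we shoot from the sonic point towards the origin. We use an arc of $\{\delta=0\}$ which may include both roots $v$ of this quadratic equation, and we conclude by a connectedness argument of Wa\.zewski type.
\item {\em Uniqueness.} With $x$ as the independent variable, the system is order preserving where $\delta<0$ and $\xi<1$. This suffices at the larger root. At the smaller root a second comparison is needed, and it uses smoothness at the sonic point.
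\item {\em Non-existence.} The value of $\delta$ at the origin changes sign at $\gamma=\frac56$. For $\frac35\le\gamma\le\frac56$ a solution would have to cross $\{\delta=0\}$ in the wrong direction. For $\gamma<\frac35$ further sonic points appear, and we rule them out in the outer region.
\item {\em Other profiles.} These bifurcate from the homogeneous (Friedman) solution $\rho=\frac23$, $\omega=\frac\mu3$ whenever its linearisation has a polynomial solution. The mechanism is that of a simple eigenvalue~\cite{CrRa}.
\end{itemize}

{\bf Plan of the paper.} Section~\ref{S:LOCAL} contains the reformulation and the local theory. Sections~\ref{S:SIGNS}--\ref{S:INNER} treat $\frac56<\gamma<\frac43$. After collecting sign conditions, we study the outer region in Proposition~\ref{P:OUTER} and the inner region in Propositions~\ref{P:EXIST} and~\ref{P:UNIQUE}. Section~\ref{S:NONEX} excludes $\gamma\le\frac56$, and Section~\ref{S:BRANCH} constructs the non-monotone profiles. The two theorems are proved in Section~\ref{S:MAIN}.

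\section{Local theory near the sonic point and the origin}\label{S:LOCAL}

Until Section~\ref{S:MAIN} we assume $0<\gamma<\frac43$, that is, $0<\mu<4$. The exponents $\gamma=1,\frac56,\frac35$ correspond to $\mu=1,\frac32,\frac{11}5$.

\subsection{An autonomous formulation}

Given a collapse profile, let $g:=y^{-3}\int_0^ys^2\rho\,ds$. By~\eqref{E:MASS}, $\rho\omega=\mu g$. Hence $\omega>0$ and $\omega(0)=\frac\mu3$. Define
\[
x:=3\omega-\mu=2+\frac{3\tilde u}{y},\qquad \xi:=y^2\omega^2\rho^{1-\gamma},\qquad \dot{}\;=\frac d{d\tau}:=3\omega y\,\pa_y .
\]
The time $\tau$ ranges over $\mathbb R$, and $x(-\infty)=0$, $x(+\infty)=2$. Equations~\eqref{E:MASS}--\eqref{E:MOM} read
\begin{equation}\label{E:G}
\dot g=-3xg,\qquad 9g=(2-x)(1+x)-\dot x+\xi^{-1}\big(\dot x+3x(\mu+x)\big).
\end{equation}
Since $\dot\rho/\rho=-3x-\dot x/(\mu+x)$, we have
\begin{equation}\label{E:XI}
\dot\xi=L\xi,\qquad L:=2\mu+(3-\mu)x+\frac{(7-\mu)\dot x}{3(\mu+x)} .
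\end{equation}
Eliminating $g$ from~\eqref{E:G} gives
\begin{multline}\label{E:SECOND}
\ddot x-\frac{(7-\mu)\dot x^2}{3(\mu+x)}+\big(\mu+(2\mu-1)x\big)\dot x-3\mu x(2-x)(\mu+x)\\
=\xi\big[\ddot x-(1-5x)\dot x-3x(2-x)(1+x)\big].
\end{multline}
Conversely, let $x>-\mu$ and $\xi>0$ solve~\eqref{E:XI}--\eqref{E:SECOND}. Define $g$ by the second equation in~\eqref{E:G}; the first one then holds. If $g>0$, the formulas
\begin{equation}\label{E:BACK}
\omega=\frac{\mu+x}3,\qquad\rho=\frac{\mu g}\omega,\qquad y^2=\frac{\xi\rho^{\gamma-1}}{\omega^2}
\end{equation}
give $\dot y=3\omega y$. They define a solution of~\eqref{E:MASS}--\eqref{E:MOM} provided that $y\to0$ and $g$ stays bounded as $\tau\to-\infty$.

Where $x\ne0,2$ we define $v$ by $\dot x=3vx(2-x)$. Then $\ddot x=3x(2-x)(\dot v+6v^2(1-x))$, and~\eqref{E:XI}--\eqref{E:SECOND} become
\begin{equation}\label{E:SYS}
\dot x=3vx(2-x),\qquad(\xi-1)(f-\dot v)=\delta,\qquad\dot\xi=L\xi .
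\end{equation}
Here $f$, $\delta$, $L$ are the following functions of $(x,v)$:
\begin{gather*}
f=(1-2v)D,\qquad\delta=av^2+bv+c,\qquad L=2\mu+(3-\mu)x+av,\\
D:=1+x+3v(1-x),\qquad a:=x\alpha,\qquad\alpha:=(7-\mu)\frac{2-x}{\mu+x},\\
b:=(6-2\mu)x-\mu-1,\qquad c:=(\mu-1)(x+\mu+1).
\end{gather*}
Solutions of~\eqref{E:SYS} are always understood to be $C^\infty$. Subscripts $x$ and $v$ denote partial derivatives. Inside a function of $(x,v)$, the symbol $\dot x$ stands for $3vx(2-x)$.

We record some elementary facts for $0\le x\le2$. We have $L\ge\min\{2\mu,6\}$ for $v\ge0$, and $D\ge1$ for $0\le v\le\frac12$. Moreover
\[
\alpha_x=-\frac{(7-\mu)(2+\mu)}{(\mu+x)^2},\qquad a_x=\mu|\alpha_x|-(7-\mu).
\]
Thus {\em $\delta$ is convex in $v$, and strictly concave in $x$ when $v\neq0$}. With $S:=(\mu+1)(v+1-\mu)$,
\begin{gather}
\delta=x\big(\alpha v^2+(6-2\mu)v+\mu-1\big)-S,\qquad x\delta_x=\delta+S+x^2\alpha_xv^2,\label{E:DELTAX}\\
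\delta(0,v)=-S,\qquad\delta(2,v)=(11-5\mu)v+(\mu-1)(\mu+3).\label{E:ENDS}
\end{gather}
We shall also use
\begin{gather*}
K:=L+\delta_v=3L-5\mu-1=3av+(9-3\mu)x+\mu-1,\qquad T:=\dot x\delta_x+f\delta_v,\\
F:=f+\delta=xP-(3v-\mu)(2v+\mu),\qquad P:=(\alpha+6)v^2+v+\mu(1-2v),\\
\Sigma:=\dot x\Big(F_x-\frac{Ff_x}f\Big)-LF\qquad(0\le v<\tfrac12).
\end{gather*}
Since $F(x,0)=\mu(\mu+x)$, we have $\Sigma(x,0)<0$.

\begin{lemma}[Crossing rules]\label{L:CROSS}
Consider a solution of~\eqref{E:SYS} at a point where $0\le x\le2$ and $v\ge0$. Put $z:=f-\dot v$, so that $\delta=(\xi-1)z$.
\begin{enumerate}
\item[(a)] We have
\begin{equation}\label{E:Z}
(\xi-1)\dot z+L\xi z=\dot\delta=\dot x\delta_x+\delta_v\dot v=T-\delta_vz .
\end{equation}
In particular $Kz=T$ when $\xi=1$. If $\delta=0$, $T>0$ and $K>0$, then $\dot\delta>0$.
\item[(b)] If $v<\frac12$, and either $\dot v=0$ or $\xi=1$, then
\begin{equation}\label{E:SIGMA}
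(1-\xi)\ddot v-K\dot v=\Sigma .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating $\delta=(\xi-1)z$ gives~\eqref{E:Z}. At a zero of $\delta$, either $z=0$ and $\dot\delta=T$, or $\xi=1$ and $\dot\delta=LT/K$. For (b) we differentiate $(1-\xi)\dot v=F-\xi f$:
\[
(1-\xi)\ddot v=(L\xi+F_v-\xi f_v)\dot v+\dot x(F_x-\xi f_x)-L\xi f .
\]
At the points in question $F=\xi f$, and the first term on the right equals $K\dot v$.
\end{proof}

\subsection{The sonic point}

We shall use the following consequence of Gr\"onwall's inequality: if $|sW'(s)|\le C|W(s)|$ and $W$ vanishes to infinite order at $s=0$, then $W\equiv0$. Indeed, $|W(s)|\le|s/s_1|^C|W(s_1)|$ for $s_1$ between $0$ and $s$. The next lemma is an instance of the classical Briot-Bouquet theorem; compare~\cite{GHJ,Sandine2}.

\begin{lemma}\label{L:SONIC}
Let $x_\ast>-\mu$. Suppose that $\delta=0$, $L>0$ and $-\delta_v/L\notin\{1,2,\dots\}$ at $(x_\ast,v_\ast)$. Then~\eqref{E:SYS} has exactly one local solution with $(x,v,\xi)(0)=(x_\ast,v_\ast,1)$. It is real-analytic, and it varies analytically along analytic families of such data $(x_\ast,v_\ast,\mu)$. The condition on $\delta_v/L$ holds whenever $K>0$.
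\end{lemma}

\begin{proof}
With $s=\xi-1$ and $Y=(x-x_\ast,v-v_\ast)$, the system is
\[
s\pa_sY=\mathcal G(s,Y):=\frac1{L(1+s)}\big(3svx(2-x),\,sf-\delta\big).
\]
We have $\mathcal G(0,0)=0$, and $A:=\pa_Y\mathcal G(0,0)$ has eigenvalues $0$ and $-\delta_v/L=1-K/L$. Hence the matrices $(n-A)^{-1}$, $n\ge1$, exist and are uniformly bounded. After rescaling $s$ by a factor $r$, we must solve
\[
Y=(s\pa_s-A)^{-1}\big(\mathcal G(rs,Y)-AY\big).
\]
We work in the Banach algebra of power series with summable coefficients, with $Y(0)=0$. The analytic implicit function theorem at $(r,Y)=(0,0)$ gives a solution for small $r$, depending analytically on the parameters.

The equation determines all Taylor coefficients of a smooth solution. The difference of two smooth solutions is therefore flat at $s=0$, and so it vanishes.
\end{proof}

\subsection{The origin}

\begin{lemma}\label{L:ORIGIN}
\begin{enumerate}
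\item[(a)] For each $\chi\in\mathbb R$ there is an orbit of~\eqref{E:SYS} on which $x$ and $v$ are analytic functions of $\xi$ near $\xi=0$, with $x=\chi\xi+O(\xi^2)$ and $v=\frac\mu3+O(\xi)$. It depends smoothly on $(\chi,\mu)$. If $\chi=0$ then $x\equiv0$, and otherwise
\begin{equation}\label{E:SLOPE}
v=\frac\mu3+\frac{F_x(0,\frac\mu3)+\delta_0/\chi}{7\mu}\,x+O(x^2),\qquad\delta_0:=\delta(0,\tfrac\mu3)=\frac{(\mu+1)(2\mu-3)}3 .
\end{equation}
If $2+5\mu\chi>0$, then~\eqref{E:BACK} defines a solution of~\eqref{E:MASS}--\eqref{E:MOM} which is analytic in $y^2$ near $y=0$, with $3\rho(0)=2+5\mu\chi$.
\item[(b)] Every solution on $(-\infty,0)$ with $0<x<2$, $v\ge0$ and $0<\xi<1$ is one of these orbits, with $\chi>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $\dot v=F+\xi\delta/(1-\xi)$. The point $(0,\frac\mu3,0)$ is an equilibrium with eigenvalues $2\mu,2\mu,-5\mu$, and the stable direction is the $v$-axis. Its unstable manifold is an analytic graph $v=V(x,\xi)$, smooth in $\mu$ (see~\cite[Chapter 13]{CoLe}). The linear part of $V-\frac\mu3$ is $(F_x(0,\frac\mu3)x+\delta_0\xi)/(7\mu)$.

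On this manifold $w=x/\xi$ satisfies $\dot w=w(3V(2-x)-L)$, and the last factor vanishes at $x=\xi=0$. Hence $dw/d\xi$ is an analytic function of $(\xi,w)$, and we solve with $w(0)=\chi$. By~\eqref{E:G}, $g$ is analytic in $\xi$, with $9g=2+5\mu\chi$ at $\xi=0$. Thus $y^2$ is analytic in $\xi$ with a simple zero at $\xi=0$.

(b) As $\tau\to-\infty$, $\xi$ decays exponentially. Since $F(x,0)\ge\mu^2$, there is an $\epsilon>0$ such that $\dot v\ge\mu^2/2$ whenever $v,\xi\le\epsilon$. So $v>\epsilon$ at all early times, or else $v$ would become negative backwards in time. Therefore $x$ also decays exponentially, and
\[
\dot v=-(3v-\mu)(2v+\mu)+o(1)(1+v^2).
\]
Fix $\epsilon'>0$. If $v\ge\frac\mu3+\epsilon'$ at a sufficiently early time, then $v$ blows up backwards in finite time. If $v\le\frac\mu3-\epsilon'$ at such a time, then $v$ becomes negative. Hence $v\to\frac\mu3$, and the orbit lies on the unstable manifold. Finally $\dot w/w$ is integrable at $-\infty$, so $w$ has a positive finite limit.
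\end{proof}

\begin{definition}[Inner solution]
An {\em inner solution} is a solution of~\eqref{E:SYS} on a neighbourhood of $(-\infty,0]$ such that $\xi(0)=1$, and $0<x<2$, $v>0$ on $(-\infty,0]$.
\end{definition}

\begin{lemma}\label{L:REDUCE}
After a translation in $\tau$, an LP profile defines a solution of~\eqref{E:SYS} on $\mathbb R$ with $0<x<2$ and $v\ge0$. It is an inner solution.
\end{lemma}

\begin{proof}
We have $0\le x\le2$ and $\dot x\ge0$, so $L\ge\min\{2\mu,6\}$. Thus $\xi$ crosses $1$ once, transversally, and we place the crossing at $\tau=0$. By~\eqref{E:SECOND}, $|\tau\ddot x|\le C(|\dot x|+|x(2-x)|)$ on bounded intervals.

Suppose $x$ takes a value $x_0\in\{0,2\}$. By monotonicity $W=(x-x_0,\dot x)$ vanishes on a half-line, and hence on one whole side of $\tau=0$. Then $W$ is flat at $0$ and so vanishes identically. This contradicts $x(-\infty)\ne x(+\infty)$.

If $v=0$ at some $\tau\le0$, then $\dot v=0$ and $\ddot v\ge0$ there. This contradicts~\eqref{E:SIGMA}, because $\Sigma(x,0)<0$.
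\end{proof}

\section{Sign conditions for $\frac56<\gamma<\frac43$}\label{S:SIGNS}

In Sections~\ref{S:SIGNS}--\ref{S:INNER} we assume $0<\mu<\frac32$. We set
\[
\uv:=\begin{cases}0,&\mu<1,\\ \frac\mu3,&\mu\ge1,\end{cases}\qquad
\sigma_0:=\begin{cases}\frac{(1-\mu)(3+\mu)}{11-5\mu},&\mu<1,\\ \frac\mu3,&\mu\ge1,\end{cases}\qquad
\RR:=(0,\tfrac13]\times[\tfrac\mu3,\tfrac12].
\]
For a positive function $\varphi$ we write $\ell(\varphi):=x\varphi_x/\varphi$.

The rectangle $\RR$ is used only for $\mu\ge1$. In that case $(\mu-1)(3-2\mu)\ge0$, which gives
\begin{equation}\label{E:ALPHAV}
\alpha v\ge\frac{5\mu(7-\mu)}{3(3\mu+1)}\ge\frac52\quad\text{on }\RR .
\end{equation}
For $\frac\mu3\le v\le\frac12$ it follows that $\delta(\frac13,v)\ge\frac v6+(\mu-1)(\mu+\frac43-\frac53v)>0$. Also $\delta(2,v)>0$. By concavity,
\begin{equation}\label{E:INR}
\mu\ge1,\quad0<x\le2,\quad\tfrac\mu3\le v\le\tfrac12,\quad\delta\le0\quad\Longrightarrow\quad(x,v)\in\RR .
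\end{equation}

\begin{lemma}[The sonic curve]\label{L:CURVE}
Let $0<x\le2$, $v>0$ and $\delta(x,v)=0$. Then $\delta_x>0$ and $K>0$. If $\mu<1$, then also $\delta_v>0$. Moreover $T>0$ in each of the cases
\[
\text{(i) }\ \delta_v\ge0,\ v\le\tfrac12;\qquad\qquad\text{(ii) }\ \delta_v\le0,\ v\ge\uv .
\]
In particular $T>0$ whenever $\uv\le v\le\frac12$.
\end{lemma}

\begin{proof}
If $\mu<1$, then $v\delta_v=av^2-c>0$, and so $K>0$. If $\mu\ge1$, then $K>0$ by its explicit formula.

If $\delta(2,v)>0$, concavity gives $\delta_x>0$. Otherwise $\mu<1$ and $v\le\sigma_0<\frac13$. Then
\[
S\ge\frac{(\mu+1)(14-4\mu)}{3+\mu}\,v\ge\frac{14}3v,\qquad x^2|\alpha_x|\le\frac{4(7-\mu)}{2+\mu}\le14,
\]
and~\eqref{E:DELTAX} again gives $\delta_x>0$.

In case (i) both terms of $T$ are nonnegative. The first is positive if $x<2$. If $x=2$, then $\mu<1$ and $v=\sigma_0$, and the second is positive.

In case (ii) we have $\mu\ge1$ and $b\le0$, so $x<1$. If $v\ge\frac12$, then $f\le0$ and $T>0$. Otherwise $(x,v)\in\RR$. By~\eqref{E:DELTAX}, $av^2\le S$, and therefore
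\[
\dot x\delta_x\ge3v(2-x)S\,(1+\ell(\alpha))\ge6vS(1-2x),\qquad\text{since }\ \ell(\alpha)=-\frac x{2-x}-\frac x{\mu+x}.
\]
From $3v\ge\mu\ge1$ we get $D\le6v$ and $1-2v\le v+1-\mu$. Thus $f\le6vS/(\mu+1)$. Using~\eqref{E:ALPHAV},
\[
T\ge6vS\Big(1-2x+\frac{\delta_v}{\mu+1}\Big)=6vSx\Big(\frac{6-2\mu+2\alpha v}{\mu+1}-2\Big)>0.\qedhere
\]
\end{proof}

For $\sigma\in[\sigma_0,\frac12]$ we have $\delta(0,\sigma)<0\le\delta(2,\sigma)$. By Lemma~\ref{L:CURVE}, $\delta(\cdot,\sigma)$ has a unique zero $x_\ast(\sigma)\in(0,2]$, which is analytic in $\sigma$. It equals $2$ only if $\mu<1$ and $\sigma=\sigma_0$. Every zero of $\delta$ with $0<x\le2$, $v>0$ and $\uv\le v\le\frac12$ is of this form. We call the solution through $(x_\ast(\sigma),\sigma,1)$ given by Lemma~\ref{L:SONIC} the {\em $\sigma$-solution}.

\begin{lemma}[No return]\label{L:NORETURN}
Let a solution satisfy $0<x<2$ and $v>0$ on $[\tau_1,\tau_2]$. Suppose that $\delta=0$ and $\uv\le v\le\frac12$ at $\tau_1$. Then $\delta>0$ on $(\tau_1,\tau_2]$.
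\end{lemma}

\begin{proof}
By Lemmas~\ref{L:CROSS} and~\ref{L:CURVE}, $\dot\delta(\tau_1)>0$. Suppose that $\tau_2$ is the next zero of $\delta$, and let $(x_i,v_i)$ be the position at $\tau_i$. Since $\delta_x(x_2,v_2)>0$, we have $\delta(x,v_2)<0$ for $x<x_2$. On $[\tau_1,\tau_2)$ we have $x<x_2$ and $\delta\ge0$, so convexity in $v$ gives $(v-v_2)\delta_v>0$ there.

Hence either $v_2<v_1$ and $\delta_v(x_2,v_2)\ge0$, or $v_2>v_1$ and $\delta_v(x_2,v_2)\le0$. In both cases $T(x_2,v_2)>0$. Then $\dot\delta(\tau_2)>0$, which is impossible.
\end{proof}

The next two lemmas are needed only for $\gamma\le1$.

\begin{lemma}\label{L:SIGMA}
Let $1\le\mu<\frac32$. Then $\Sigma<0$ for $0<x<2$ and $0\le v\le\frac\mu3$. Moreover, if $0<x_-<x_+\le\frac13$, $\frac\mu3<v_+<v_-<\frac12$ and $\Sigma(x_-,v_-)\le0$, then $\Sigma(x_+,v_+)<0$.
\end{lemma}

\begin{proof}
Let $M:=M_1+M_2-M_3$, where
\[
M_1:=\frac1{v(2-x)},\qquad M_2:=\frac{7-\mu}{3(\mu+x)},\qquad M_3:=\frac{3v-1}D=-\frac{f_x}f .
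\]
Then $L/\dot x=\frac\mu{3vx}+M_1+M_2$. Inserting $F=xP-(3v-\mu)(2v+\mu)$, we find
\[
\frac\Sigma{2-x}=(3v-\mu)\mathcal A-3x^2\mathcal B,\qquad
\mathcal A:=xP+(2v+\mu)(\mu+3xvM),\qquad\mathcal B:=|\alpha_x|v^3+vPM .
\]
For $0<v<\frac12$ we have $P>\alpha v^2$ and $M_1\ge1\ge2M_3$. So $\mathcal A,\mathcal B>0$, which proves the first claim. For the second we show that
\[
Q:=\frac{3x^2\mathcal B}{(3v-\mu)\mathcal A}
\]
is nonincreasing in $v$ and strictly increasing in $x$ on $\RR\cap\{v>\frac\mu3\}$. There $D\ge2$, $0\le M_3\le\frac14$ and $M_2\ge1$.

{\em Dependence on $v$.} Both $P/v^2$ and $M$ decrease, because $\pa_vM_3=6/D^2$. Hence $\mathcal B/v^3$ decreases. The function $(3v-\mu)/v^3$ increases for $v\le\frac\mu2$. Finally $P_v>0$ and
\[
\pa_v(vM)=M_2-M_3-\frac{6v}{D^2}\ge1-\frac14-\frac34=0,
\]
so $\mathcal A$ increases.

{\em Dependence on $x$.} We have $0\le\ell(M_1)\le\frac15$, $-\frac14\le\ell(M_2)\le0$ and $0\le x\pa_xM_3=xM_3^2\le\frac14M_3$. Since $M_2\ge M_3$ and $M_1\ge2M_3$, this gives $-\frac14\le\ell(M)\le\frac15$. Also $-\frac9{20}\le\ell(\alpha)\le\ell(P)\le0$ and $\ell(|\alpha_x|)\ge-\frac12$. Therefore $\ell(\mathcal B)\ge-\frac7{10}$ and $\ell(\mathcal A)\le\frac65$, so that $\ell(Q)\ge\frac1{10}$.
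\end{proof}

\begin{lemma}\label{L:MONO}
Let $1\le\mu<\frac32$, and put $U:=\dot x/L$ and $\nu:=\delta_v/L$. On $\RR$ the functions $-f$, $\nu$ and $U\delta_x$ are nondecreasing in $x$ and in $v$. The last one is strictly increasing in $x$.
\end{lemma}

\begin{proof}
On $\RR$ we have $f_x=(1-2v)(1-3v)\le0$ and $f_v=1-5x-12v(1-x)<0$. Since $a_x=\alpha(1+\ell(\alpha))>0$, both $L$ and $\nu=2-(5\mu+1)/L$ increase in each variable. The positive functions $\delta_x=a_xv^2+(6-2\mu)v+\mu-1$ and $U=(\frac\mu{3vx}+M_1+M_2)^{-1}$ increase in $v$.

It remains to show $\ell(U)>\frac37>-\ell(\delta_x)$. Let $s=\frac x{2-x}\le\frac15$ and $q=\frac x{\mu+x}\le\frac14$. Then
\[
\frac{7vx}U\Big(\ell(U)-\frac37\Big)=\frac{4\mu}3-s(3+7s)-\frac{(7-\mu)v}3\,q(3-7q)\ge\frac43-\frac{22}{25}-\frac9{28}>0 .
\]
Let $\beta:=\mu|\alpha_x|\le18(1-q)^2$. We have $x\delta_{xx}=-2q\beta v^2$, and $v\le\frac12$ gives $\delta_x\ge(a_x+8)v^2\ge(\beta+2)v^2$. So it suffices to check $(14q-3)\beta<6$. This is trivial for $q\le\frac3{14}$. For larger $q$ the left-hand side is at most $9(\frac{11}{14})^2<6$.
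\end{proof}

\section{The outer region $\xi>1$}\label{S:OUTER}

\begin{lemma}[Far field]\label{L:FAR}
Suppose that a solution satisfies $\xi>1$, $0<x<2$, $0<v\le\frac34$ and $g>0$ for all large $\tau$. Then $y\to\infty$ and $\omega\to2-\gamma$ as $\tau\to\infty$. The functions $y^{\frac2{2-\gamma}}\rho$ and $y^{\frac{\gamma-1}{2-\gamma}}\tilde u$ have finite nonzero limits.
\end{lemma}

\begin{proof}
Here $\xi$ grows exponentially, $\delta$ is bounded, and $D\ge\frac34$. From $\dot v=(1-2v)D-\delta/(\xi-1)$ we see that $v\to\frac12$ exponentially. Now
\[
\frac d{d\tau}\log\frac x{2-x}=6v,\qquad\dot g=-3xg,\qquad\dot y=(\mu+x)y .
\]
Hence $e^{3\tau}(2-x)$, $e^{6\tau}g$ and $e^{-(\mu+2)\tau}y$ have positive limits. Since $\mu+2=3(2-\gamma)$, the claim follows.
\end{proof}

\begin{proposition}[Global continuation]\label{P:OUTER}
Let $\sigma\in[\sigma_0,\frac12)$ and $x_\ast(\sigma)<2$. Then the $\sigma$-solution exists for all $\tau>0$, and there $\xi>1$, $0<x<2$ and $0<v<\frac12$.
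\end{proposition}

\begin{proof}
As long as $0<v<\frac12$, the solution can be continued, $0<x<2$, and $\xi$ increases. By Lemma~\ref{L:NORETURN}, $\delta>0$. Hence $\dot v<f$, and $v$ cannot reach $\frac12$. If $\mu<1$ then $\delta(x,0)<0$, so $v$ cannot reach $0$ either.

Let $\mu\ge1$. We claim that
\[
E:=(1+x)K-T>0\qquad\text{for }0<x<2,\quad0\le v\le\tfrac12 .
\]
Note that $1+x-f=(5x-1)v+6(1-x)v^2$. Using $xa_x\le a$, we obtain $E\ge avE_1+E_2$, where
\begin{align*}
E_1&=1-2v+6v^2+x(1+10v-9v^2)>0,\\
E_2&=(2\mu+(3-\mu)x)(1+x)+b(1+x-f)-3vx(2-x)\big((6-2\mu)v+\mu-1\big).
\end{align*}
The function $E_2$ is quadratic in $v$, with leading coefficient $-6[(3-\mu)x^2+(\mu+1)(1-x)]<0$. It is positive at $v=0$, and at $v=\frac12$ it equals $(\mu-1)(1-x)^2+(13-4\mu)x^2>0$. This proves the claim.

By~\eqref{E:Z}, $z=T/K<1+x$ at $\tau=0$. At any later time with $z=1+x$ we would have $(\xi-1)\dot z\le-E<0$, while $\dot x>0$. Thus $z<1+x$ persists. It follows that $\dot v>f-1-x\ge-Cv$, so $v$ stays positive.
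\end{proof}

\section{The inner region $0<\xi<1$}\label{S:INNER}

\subsection{Existence}

\begin{proposition}\label{P:EXIST}
There is a $\sigma\in(\sigma_0,\frac12)$ for which the $\sigma$-solution is an inner solution.
\end{proposition}

\begin{proof}
Let $\sigma\in[\sigma_0,\frac12]$, and follow the $\sigma$-solution backwards from $\tau=0$ as long as $\uv\le v\le\frac12$. By Lemmas~\ref{L:CROSS} and~\ref{L:CURVE}, $\dot\delta>0$ at every zero of $\delta$, including $\tau=0$. Hence $\delta<0$ for $\tau<0$. Since $\xi$ decreases away from $1$ and $(x,v)$ is bounded, the solution exists until $v$ leaves $[\uv,\frac12]$. Define
\begin{align*}
\mathcal X&:=\{\sigma\ |\ \text{for some }\tau_0<0,\ v(\tau_0)<\uv\text{ and }v<\tfrac12\text{ on }[\tau_0,0]\},\\
\mathcal Y&:=\{\sigma\ |\ \text{for some }\tau_0<0,\ v(\tau_0)>\tfrac12\text{ and }v>\uv\text{ on }[\tau_0,0]\}.
\end{align*}
These sets are disjoint. By Lemma~\ref{L:SONIC} and continuous dependence, they are open in $[\sigma_0,\frac12]$.

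For $\sigma=\frac12$ we have $\dot v(0)=-T/K<0$, so $\frac12\in\mathcal Y$. Next, $\sigma_0\in\mathcal X$. If $\mu\ge1$, this follows from $K\dot v(0)=-\Sigma>0$. If $\mu<1$, then $x\equiv2$, and $\delta<0$ means $v<\sigma_0$. On $[0,\frac12]$ the function $F(2,v)=6v^2+(2-5\mu)v+\mu(\mu+2)$ is positive, since $5\mu v\le2v+\frac32\mu$. As $\dot v=F+O(\xi)$ for small $\xi$, the function $v$ becomes negative backwards in time.

By connectedness there is a $\sigma\in(\sigma_0,\frac12)$ outside $\mathcal X\cup\mathcal Y$. Suppose that its backward orbit reaches $v\in\{\uv,\frac12\}$, and consider the first time that it does.

If $v=\frac12$, then $\dot v=\delta/(1-\xi)<0$, so $\sigma\in\mathcal Y$. If $v=\uv$, then $\dot v\ge0$. Equality would give $\ddot v<0$, by~\eqref{E:SIGMA} and $\Sigma(x,\uv)<0$, which is incompatible with $v>\uv$ at later times. So $\dot v>0$ and $\sigma\in\mathcal X$. Both cases are excluded, and hence $\uv<v<\frac12$ on $(-\infty,0]$.
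\end{proof}

\subsection{Uniqueness}

\begin{lemma}[A priori bounds]\label{L:APRIORI}
Every inner solution satisfies $\delta<0$ for $\tau<0$, and $\uv\le v<\frac12$ for $\tau\le0$. If $\mu\ge1$, then also $\dot v\ge0$ and $(x,v)\in\RR$ for $\tau\le0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:ORIGIN}, $v\to\frac\mu3$ and $\delta\to\delta_0<0$ as $\tau\to-\infty$. Let $\tau_1\le0$ be the first zero of $\delta$. Before $\tau_1$ we have $\dot v<f$, so $v<\frac12$ on $(-\infty,\tau_1]$.

Let $\mu\ge1$, and suppose that $(\tau_-,\tau_+)$ is a component of $\{\tau<\tau_1\,|\,\dot v<0\}$. If $\tau_1<0$, then $\dot v(\tau_1)=f>0$. So at $\tau_+$ either $\xi<1$, $\dot v=0$ and $\ddot v\ge0$, or $\xi=1$ and $\dot v\le0$. In both cases~\eqref{E:SIGMA} gives $\Sigma\ge0$ at $\tau_+$, and therefore $v(\tau_+)>\frac\mu3$. This forces $\tau_->-\infty$. At $\tau_-$ we have $\dot v=0$ and $\ddot v\le0$, so $\Sigma\le0$. By~\eqref{E:INR} both positions lie in $\RR$, and we have contradicted Lemma~\ref{L:SIGMA}. Thus $\dot v\ge0$ and $v\ge\frac\mu3$ up to $\tau_1$.

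For all $\mu$, Lemma~\ref{L:NORETURN} now applies at $\tau_1$. Since $\delta=0$ at $\tau=0$, we conclude that $\tau_1=0$.
\end{proof}

\begin{proposition}\label{P:UNIQUE}
There is at most one inner solution.
\end{proposition}

\begin{proof}
By Lemmas~\ref{L:SONIC} and~\ref{L:ORIGIN}, an inner solution is determined by its parameter $\chi>0$. Suppose that there are two, labelled $1$ and $2$, with $\chi_1<\chi_2$.

{\em Step 1: comparison at equal $x$.} Let $\bar x$ be the smaller of the two sonic values of $x$. On $(0,\bar x)$ both solutions satisfy
\[
\frac{d\log\xi}{dx}=\frac{L}{3vx(2-x)},\qquad\frac{dv}{dx}=\frac{f+\delta/(1-\xi)}{3vx(2-x)} .
\]
For small $x$ we have $\xi_2<\xi_1$, and also $v_2>v_1$ by~\eqref{E:SLOPE} and $\delta_0<0$. The first right-hand side decreases in $v$, so $\xi_2/\xi_1$ decreases while $v_2>v_1$. At a first point with $v_2=v_1$, the bounds $\delta<0$ and $\xi_2<\xi_1<1$ would give $dv_2/dx>dv_1/dx$. This is impossible, so the ordering persists.

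At $\bar x$ we therefore have $\xi_2<\xi_1=1$ and $v_2\ge v_1$. Since $\delta(\bar x,v_2)<0=\delta(\bar x,v_1)$, convexity yields
\begin{equation}\label{E:SLOW}
\delta_v<0\quad\text{at the sonic point of solution }1 .
\end{equation}
For $\mu<1$ this contradicts Lemma~\ref{L:CURVE}.

{\em Step 2: comparison at equal $\xi$.} Let $\mu\ge1$, and regard both solutions as smooth functions of $\xi\in[0,1]$. By Step 1 and $\dot v_2\ge0$, we have $x_2>x_1$ and $v_2\ge v_1$ on $(0,1)$. Both solutions lie in $\RR$. Dividing~\eqref{E:Z} by $L$ gives
\[
\xi(\xi-1)\pa_\xi z+\xi z=U\delta_x+\nu\dot v .
\]
Let $\zeta:=z_2-z_1$, and let $[\,\cdot\,]$ denote the value on solution $2$ minus the value on solution $1$. Since $[\dot v]=[f]-\zeta$,
\[
\xi(\xi-1)\pa_\xi\zeta+(\xi+\nu_1)\zeta=[U\delta_x]+[\nu]\,\dot v_2+\nu_1[f].
\]
By Lemmas~\ref{L:MONO} and~\ref{L:APRIORI}, $\nu_1$ is nondecreasing in $\xi$, and so it is negative by~\eqref{E:SLOW}. The same lemmas now show that the right-hand side is strictly positive.

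Let $I>0$ solve $\xi(\xi-1)\pa_\xi I=(\xi+\nu_1)I$ on $(0,1)$. Then $I\zeta$ is strictly decreasing. Near $\xi=0$, $I$ is comparable to $\xi^{-\nu_1(0)}$. Near $\xi=1$, it is comparable to $(1-\xi)^{1+\nu_1(1)}$, and $1+\nu_1=K/L>0$. Since $\zeta$ is bounded, $I\zeta$ tends to zero at both ends. This is a contradiction.
\end{proof}

\section{The range $0<\gamma\le\frac56$}\label{S:NONEX}

In this section $\frac32\le\mu<4$, so that $\delta(x,0)=c>0$.

\subsection{Location of the sonic point}

\begin{lemma}\label{L:LOCATE}
If there is an inner solution, then $\mu>\frac{11}5$, and its position $(x_\ast,v_\ast)$ at $\tau=0$ satisfies $v_\ast>\frac73$ and $x_\ast v_\ast\ge3$.
\end{lemma}

\begin{proof}
Let $\bar v\in(0,v_\ast]$ be the smallest positive root of $\delta(x_\ast,\cdot)$.

{\em Step 1: $\delta_x(x_\ast,\bar v)\le0$.} Suppose not. Then $\delta(x,\bar v)<0$ for $0\le x<x_\ast$. In particular $\bar v>\mu-1\ge\frac\mu3$, by~\eqref{E:ENDS}.

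Along the solution, $\delta>0$ at early times. For $\mu>\frac32$ this holds because $\delta_0>0$. For $\mu=\frac32$ we have $F_x=\delta_x>0$ and $\delta_v=-\frac52$ at $(0,\frac12)$, so~\eqref{E:SLOPE} gives $\delta=\frac{16}{21}\delta_x(0,\frac12)x+O(x^2)$.

Let $(x_1,v_1)$ be the position at the first zero of $\delta$. Before that time the solution cannot meet $v=\bar v$. Hence $v<\bar v$, and $\delta_v<0$ by convexity. Thus $v_1\le\bar v$ and $\delta_v(x_1,v_1)\le0$. Moreover $\delta_x(x_1,v_1)>0$. This is our assumption if $x_1=x_\ast$, and otherwise it follows from $\delta(x_\ast,v_1)\ge0$ and strict concavity. Therefore $\delta(0,v_1)<0$, which means $v_1>\mu-1\ge\frac12$.

If $x_1>1$, concavity would give $\delta<0<\delta_x$ at $(1,v_1)$. However, for $\mu\le3$ we have $|5-3\mu|\le2(\mu-1)$, and so
\[
\delta(1,v)\ge v^2+(5-3\mu)v+(\mu-1)(\mu+2)>0 .
\]
For $\mu\ge3$ we have
\[
(\delta-2\delta_x)(1,v)=(7-\mu)\Big(\frac{\mu+3}{(\mu+1)^2}v^2-v\Big)+\mu(\mu-1)\ge-4+6>0 .
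\]
Hence $x_1\le1$. At $(x_1,v_1)$ we then have $f\le0$, so $T>0$, and also $K>0$. Lemma~\ref{L:CROSS} gives $\dot\delta>0$, which is impossible at the first zero of a positive function.

{\em Step 2.} By Step 1 and strict concavity, $\delta$ and $\delta_x$ are negative at $(x,\bar v)$ for $x_\ast<x\le2$. Taking $x=2$ gives $(5\mu-11)\bar v>(\mu-1)(\mu+3)$. So $\mu>\frac{11}5$, and $\bar v>\frac73$ because
\begin{equation}\label{E:SEVEN}
3(\mu-1)(\mu+3)-7(5\mu-11)=(4-\mu)(17-3\mu)>0 .
\end{equation}

{\em Step 3.} Suppose $x_\ast\bar v<3$. Then $x:=3/\bar v$ lies in $(x_\ast,\frac97)$, so $\delta$ and $\delta_x$ are negative at $(x,\frac3x)$.

If $x\le\frac23$, then $a_x(x)\ge a_x(\frac23)=(7-\mu)\frac{6\mu-4}{(3\mu+2)^2}\ge\frac{15}{49}$, since this expression decreases for $2\le\mu\le4$. Hence
\[
x^2\delta_x=9a_x+(18-6\mu)x+(\mu-1)x^2\ge\frac{135}{49}-6x+3x^2\ge\frac{135}{49}-\frac83>0 .
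\]
If $\frac23\le x\le\frac97$, consider $x\delta=9\alpha+3b+cx$. Its derivative in $\mu$ is
\[
-\frac{9(2-x)(7+x)}{(\mu+x)^2}+x^2+(2\mu-6)x-3\le-\frac{45}{28}+\frac{60}{49}<0 .
\]
So $x\delta$ is at least its value at $\mu=4$, namely $27\frac{2-x}{4+x}+3x^2+9x-15$. This increases for $x\ge\frac23$ and equals $\frac1{21}$ at $x=\frac23$. Both cases give a contradiction.
\end{proof}

\subsection{Obstruction in the outer region}

\begin{proposition}\label{P:NONEX}
There is no LP profile for $\frac32\le\mu<4$.
\end{proposition}

\begin{proof}
Suppose there is one. We use the variables $\eta:=xv\ge0$ and $h:=2-x$, and in this proof $x$-derivatives are taken at fixed $\eta$. By Lemmas~\ref{L:REDUCE} and~\ref{L:LOCATE}, $\mu>\frac{11}5$ and $\eta_\ast:=\eta(0)\ge3$. The system becomes
\begin{equation}\label{E:ETA}
\dot x=3\eta h,\qquad(\xi-1)(\Phi-\dot\eta)=\Delta,\qquad L=6+(\mu-3)h+\alpha\eta,
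\end{equation}
where
\[
\Phi:=(\eta-1)(3\eta-6+5h)+h^2,\qquad\Delta:=x\delta=\alpha\eta^2+b\eta+cx .
\]
Let $B_1:=L\Phi+\dot x\Phi_x$ and $B_2:=L\Phi-\dot x\Delta_x$. Differentiating~\eqref{E:ETA} and using $\Delta_\eta=\delta_v$, we obtain
\begin{equation}\label{E:B}
(\xi-1)\ddot\eta+K\dot\eta=(\xi-1)B_1+B_2\qquad\text{whenever }\dot\eta=0\text{ or }\xi=1 .
\end{equation}

{\em Step 1: $B_1,B_2>0$ for $\eta\ge3$ and $0\le h\le2$.} We have $L\ge6+2h$, because $\mu-3+3\frac{7-\mu}{\mu+2}\ge2\sqrt{27}-8>2$. With $e=\eta-3$ this gives
\[
B_1\ge(18-9h)e^2+(54-27h+4h^2)e+36-18h+8h^2+2h^3>0 .
\]
Next,
\[
\Delta_x\le-\frac{7-\mu}{\mu+2}\eta^2+(6-2\mu)\eta+(\mu-1)(\mu+5-2h).
\]
For $2\le\mu\le4$, the $\mu$-derivative of the right-hand side is at least $\frac14\eta^2-2\eta+4\ge0$. Hence
\begin{equation}\label{E:DX}
\Delta_x\le27-2\eta-\tfrac12\eta^2-6h .
\end{equation}
In particular $\Delta_x\le\frac{33}2-6h$. Since $3\Phi\ge(6+10h)\eta$, we get $3B_2/\eta\ge36-\frac{153}2h+74h^2>0$.

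{\em Step 2: the case $K\ge0$ at $\tau=0$.} By~\eqref{E:B}, $\dot\eta(0)>0$. At a first later zero of $\dot\eta$ we would have $\ddot\eta>0$, which is impossible. So $\eta\ge3$ for all $\tau\ge0$. There $\Phi\ge\frac23\eta^2$ and $|\Delta|\le C\eta^2$, while $\xi\to\infty$. Thus $\dot\eta\ge\frac12\eta^2$ eventually, and $\eta$ blows up in finite time. This is a contradiction.

From now on we assume that $\kappa:=-K|_{\tau=0}$ is positive. We shall show that $\eta$ becomes negative.

{\em Step 3: bounds at the sonic point.} The formula for $K$ forces $\mu>\frac{17}5$ and $x_\ast>1$. Since $\alpha\ge\frac h2$, it also gives
\[
0<\kappa\le3-3h_\ast-\tfrac32h_\ast\eta_\ast .
\]
So $\kappa\le3$ and $h_\ast<\frac25$, and then $\eta_\ast>\frac73x_\ast>\frac{56}{15}$. On $[0,2]$ we have $-9\le b<0$. We also have $3c+7b>0$, as one checks at the endpoints using~\eqref{E:SEVEN}. At the sonic point, therefore,
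\[
0=\Delta\ge\tfrac12h_\ast\eta_\ast^2-9(\eta_\ast-\tfrac73x_\ast)>6h_\ast-9(\eta_\ast-\tfrac73x_\ast).
\]
It follows that $\eta_\ast>\frac{14}3-\frac53h_\ast>4$.

{\em Step 4.} Let $G(h,\eta):=B_2+\kappa(\Phi+\Delta)$ on the box $\mathcal Q:=[0,h_\ast]\times[0,\eta_\ast]$. We claim that
\[
G\le G_\ast:=G(h_\ast,\eta_\ast)\quad\text{on }\mathcal Q .
\]
The function $G$ is a cubic in $\eta$. Its leading coefficient is nonnegative, and its quadratic coefficient is at least $18-9\alpha>0$. So $G$ is convex in $\eta\ge0$, and it suffices to consider the sides $\eta=\eta_\ast$ and $\eta=0$.

For $\eta\ge4$ we have $L_h\ge\frac{12}5$, $L\ge6$, $\Phi\ge\frac92\eta$, $\Phi_h\ge\frac{15}4\eta$ and $\Delta_{xx}>0$. By~\eqref{E:DX}, $\Delta_x\le11$. Thus
\[
G_h=L_h\Phi+(L+\kappa)\Phi_h-(3\eta+\kappa)\Delta_x+3\eta h\Delta_{xx}\ge\Big(\frac{54}5+\frac{45}2-33\Big)\eta+4\kappa>0 .
\]
This gives $G(h,\eta_\ast)\le G_\ast$. On the other side,
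\[
G(h,0)=(2\mu-(\mu-3)x)\,x(1+x)+\kappa\mu x(\mu+x)
\]
increases in $x$, so $G(h,0)\le G(0,0)$. Finally
\[
G(0,\eta_\ast)-G(0,0)=\eta_\ast\big[(6+\kappa)(3\eta_\ast-9)+\kappa(11-5\mu)\big]\ge\eta_\ast(18-6\kappa)\ge0 .
\]
This proves the claim.

On both sides $\eta=0$ and $\eta=\eta_\ast$ we have $B_2>0$. Since $\Phi+\Delta$ is convex in $\eta$, there is an $\epsilon>0$ such that
\begin{equation}\label{E:GAP}
\kappa(\Phi+\Delta)\le G_\ast-\epsilon\quad\text{on }\mathcal Q .
\end{equation}

{\em Step 5.} Let $Z:=\Phi+\Delta-\dot\eta$, so that $(1-\xi^{-1})Z=\Delta$. Differentiating,
\[
(1-\xi^{-1})\dot Z=K\dot\eta-B_2 .
\]
Hence $\dot\eta(0)=-B_2/\kappa<0$ and $\kappa Z(0)=G_\ast$. As long as $\dot\eta<0$, the solution stays in $\mathcal Q$. There $K\le-\kappa$, because $L$ increases in $h$ and $\eta$. So
\[
(1-\xi^{-1})\dot Z\ge\kappa Z-G\ge\kappa\,(Z-Z(0)).
\]
The integrating factor of this inequality is comparable to $\tau^{-\kappa/L(0)}$ as $\tau\to0^+$. Since $\kappa/L(0)\le\frac12$ and $Z-Z(0)=O(\tau)$, we conclude that $Z\ge Z(0)$. By~\eqref{E:GAP}, $\kappa\dot\eta\le-\epsilon$. This bound therefore persists for all $\tau>0$, which contradicts $\eta\ge0$.
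\end{proof}

\section{Non-monotone profiles}\label{S:BRANCH}

The Friedman solution is $x\equiv0$. For small $(x,\dot x)$ we have $L>0$, and we may use $\xi$ as the independent variable in~\eqref{E:XI}--\eqref{E:SECOND}. The result is a second order equation for $x(\xi)$ which is regular for $\xi\ne0,1$. With $\theta=\xi\pa_\xi$, its linearisation at $x=0$ is
\begin{equation}\label{E:LIN}
(\theta-1)\Big(\theta+\frac32\Big)\phi=\xi\Big(\theta-\frac3{2\mu}\Big)\Big(\theta+\frac1\mu\Big)\phi .
\end{equation}
The solution which is regular at the origin is
\[
\phi_\mu(\xi)=\xi\;{}_2F_1\Big(1-\frac3{2\mu},\,1+\frac1\mu;\,\frac72;\,\xi\Big).
\]
For $\mu=\mu_j:=\frac3{2j}$ this is a polynomial of degree $j$, whose leading coefficient has the sign $(-1)^{j-1}$.

\begin{proposition}\label{P:BRANCH}
Let $j\ge2$. There is a smooth function $\mu(\chi)$ near $\chi=0$, with $\mu(0)=\mu_j$, such that the following holds when $(-1)^{j-1}\chi$ is small and positive. The orbit of Lemma~\ref{L:ORIGIN}(a) with parameters $(\chi,\mu(\chi))$ extends to a real-analytic collapse profile with one sonic point and $x<2$. It is not an LP profile. If $j=3$, then $x>0$ for $y>0$.
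\end{proposition}

\begin{proof}
{\em Step 1: matching.} The orbits from the origin have the form $x=\chi\,\phi^0(\xi;\chi,\mu)$, where $\phi^0$ is smooth and $\phi^0(\cdot\,;0,\mu)=\phi_\mu$.

Near $(0,\mu-1)$ the curve $\{\delta=0\}$ is a graph over $x$, since $\delta_v=-\mu-1$ at that point. For $\mu=\mu_j$ we have there $-\delta_v/L=\frac12+\frac j3$, which is not an integer. Lemma~\ref{L:SONIC} therefore gives analytic solutions $x=x_\ast\phi^1(\xi;x_\ast,\mu)$ through the sonic point, for $(x_\ast,\mu)$ near $(0,\mu_j)$. Here $\phi^1(\cdot\,;0,\mu)$ is the solution of~\eqref{E:LIN} which is analytic at $\xi=1$ and equals $1$ there.

For small $\chi$ and $x_\ast$, both families extend to $\xi=\frac12$. With $x_\ast=\lambda\chi$, they match if
\begin{equation}\label{E:MATCH}
(\phi^0,\pa_\xi\phi^0)(\tfrac12;\chi,\mu)=\lambda\,(\phi^1,\pa_\xi\phi^1)(\tfrac12;\lambda\chi,\mu).
\end{equation}
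This holds at $\chi=0$, $\mu=\mu_j$, $\lambda=\phi_{\mu_j}(1)\ne0$. Up to sign, the Jacobian of~\eqref{E:MATCH} in $(\lambda,\mu)$ at this point is the $\mu$-derivative of the Wronskian of $\phi_\mu$ and $\phi^1(\cdot\,;0,\mu)$.

By Gauss's connection formula~\cite[15.3.6]{AbSt}, the coefficient of the non-analytic term $(1-\xi)^{\frac32+\frac1{2\mu}}$ in $\phi_\mu$ is
\[
\frac{\Gamma(\frac72)\,\Gamma(-\frac32-\frac1{2\mu})}{\Gamma(1-\frac3{2\mu})\,\Gamma(1+\frac1\mu)} .
\]
The Wronskian is a nonvanishing multiple of this coefficient, so it has a simple zero at $\mu_j$. The implicit function theorem now solves~\eqref{E:MATCH} for $(\lambda,\mu)$ as functions of $\chi$.

{\em Step 2: continuation.} For any fixed $\xi_0>1$ and small $\chi$, the matched solution exists on $[0,\xi_0]$ with $L>0$. As $\chi\to0$, $x/\chi$ converges to $\phi_{\mu_j}$ in $C^1([0,\xi_0])$. Away from the zeros of $\phi_{\mu_j}$, $v$ converges to $\frac{\mu_j}3\theta\phi_{\mu_j}/\phi_{\mu_j}$, and this tends to $\frac12$ as $\xi\to\infty$.

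On $0\le x\le2$ we have $f\ge\frac12$ at $v=\frac14$ and $f\le-\frac38$ at $v=\frac34$, while $\delta$ is bounded. Hence, for large $\xi_0$ and $\mu$ near $\mu_j$, the set
\[
\{0<x<2,\ \tfrac14<v<\tfrac34,\ \xi\ge\xi_0\}
\]
is forward invariant. We fix $\xi_0$ large and then take $(-1)^{j-1}\chi>0$ small. The solution lies in this set at $\xi_0$. By Lemmas~\ref{L:ORIGIN} and~\ref{L:FAR}, it defines a real-analytic collapse profile. It satisfies $x<2$, and $\xi$ is strictly increasing.

At the sonic point $v$ is close to $\mu_j-1<0$, so $x\dot x<0$ there. This cannot happen for an LP profile. Finally,
\[
\phi_{\mu_3}(\xi)=\xi\Big(1-\frac{12}7\xi+\frac{16}{21}\xi^2\Big),
\]
and the quadratic factor has discriminant $-\frac{16}{147}<0$. So $x>0$ when $j=3$.
\end{proof}

\section{Proof of the main theorems}\label{S:MAIN}

\begin{proof}[Proof of Theorem~\ref{T:MAIN}]
Let $\gamma\ge\frac43$, and suppose that an LP profile exists. The identity $\rho\omega=\mu g$ still holds. If $\mu=0$, then $\omega\equiv0$, which contradicts $\omega\to\frac23$. If $\mu<0$, then $\frac\mu3\le\omega<0$, and
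\begin{equation}\label{E:RHOPRIME}
\frac{y\omega\rho'}\rho=\mu-3\omega-y\omega'
\end{equation}
gives $\rho'\ge0$. This contradicts $\rho\to0$. The range $0<\gamma\le\frac56$ is excluded by Proposition~\ref{P:NONEX}.

Let $\frac56<\gamma<\frac43$. Propositions~\ref{P:EXIST} and~\ref{P:OUTER} give an analytic solution of~\eqref{E:SYS} on $\mathbb R$ with $0<x<2$, $v>0$ and $\xi$ increasing. By Lemmas~\ref{L:ORIGIN} and~\ref{L:FAR}, formula~\eqref{E:BACK} turns it into an LP profile with the stated regularity and asymptotics. The bounds~\eqref{E:PROPS} follow from $0<x<2$, $\dot x>0$ and~\eqref{E:RHOPRIME}.

Any other LP profile gives an inner solution by Lemma~\ref{L:REDUCE}. By Proposition~\ref{P:UNIQUE} and Lemma~\ref{L:SONIC}, it agrees with ours on a neighbourhood of $(-\infty,0]$. The system is regular for $\xi>1$, so the two agree on $\mathbb R$. By~\eqref{E:G} and~\eqref{E:BACK} the profiles coincide.
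\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:SECOND}]
Part (b) is Proposition~\ref{P:BRANCH}, with $\varepsilon=(-1)^{j-1}\chi$ and $\gamma=\frac{4-\mu}3$.

In part (a) we have $1\le\mu\le\frac{11}5$ and $0\le x<2$. Let $J$ be the maximal interval starting at $-\infty$ on which $\xi<1$. If $x$ vanishes at a point of $J$, then so does $\dot x$, and $x\equiv0$ on $J$. In that case $L=2\mu$, so $\xi$ crosses $1$ transversally. The flatness argument of Lemma~\ref{L:REDUCE} then gives $x\equiv0$ on $\mathbb R$, which is false. Hence $x>0$ on $J$.

Since $x(-\infty)=0$, we have $v>0$ at arbitrarily early times. At a zero of $v$ in $J$ we would have $\dot v=1+x+c/(1-\xi)>0$. Therefore $v>0$ on $J$. It follows that $J$ ends at a finite time, which we take to be $\tau=0$. If $v(0)=0$, then $\dot v(0)\le0$. But $K>0$, and~\eqref{E:SIGMA} gives $K\dot v(0)=-\Sigma>0$. So $v(0)>0$, and we have an inner solution.

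By Lemma~\ref{L:LOCATE}, this is possible only if $\mu<\frac32$. As in the previous proof, the profile then coincides with the LP profile.
\end{proof}

\end{document}
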